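\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hC}{\widehat{\C}}
\newcommand{\hR}{\widehat{\R}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\dimh}{\dim_H}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Conformal limit sets and smooth curves]{On the intersections of conformal limit sets and Julia sets with smooth curves}
\author{Claude}
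\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask how large the intersection of a planar conformal limit set $E$ and a $C^1$--curve can be. We show that its Hausdorff dimension is at most $\max\{0,\dimh(E)-1\}$, unless some analytic arc is straight in a positive dimensional family of linearizing coordinates. For the Julia set of an arbitrary hyperbolic rational map $f$ we determine the exceptions. Either the bound holds for every $C^1$--curve, or an iterate of $f$ is a factor of a real rational map and the largest intersection is attained on a periodic real algebraic curve. No Diophantine or genericity condition is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Our objects are the limit sets of finite conformal iterated function systems in the plane, in the sense of Mauldin and Urba\'nski \cite{mu,mu2}. The maps are allowed to be composed along the paths of a graph, so that the Julia sets of all hyperbolic rational maps are included. Such a set $E$ is compact and has positive and finite Hausdorff measure in its dimension $t$. We want to know how much of $E$ can lie on a single $C^1$--curve $M$, that is, on a one--dimensional $C^1$--submanifold.

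Mattila \cite{ma} proved for self--similar sets, and K\"aenm\"aki \cite{ka} for conformal systems, that $\mathcal H^t(E\cap M)>0$ forces $E$ to lie on a line or on analytic curves, respectively. For Julia sets there is a related theorem of Eremenko and van Strien \cite{evs}: if a relatively open part of the Julia set lies on a smooth curve, then the whole set lies on a circle. These results concern intersections of the largest conceivable size. The typical size is much smaller. By Marstrand's theorem \cite{mar},
\begin{equation}\label{eq:bound}
  \dimh(E\cap M)\le\max\{0,t-1\}
\end{equation}
for almost every line $M$, and for $t>1$ equality holds for a positive measure set of lines. The sharp form of the rigidity problem is therefore to decide when \eqref{eq:bound} holds for \emph{every} curve, and to identify the curves that do better.

Questions of this kind go back to Furstenberg \cite{fu}. The bound \eqref{eq:bound} was proved for all lines and homogeneous self--similar sets with irrational rotation by Shmerkin \cite{sh} and Wu \cite{wu}. Shmerkin and Usuki \cite{su} have recently treated non--homogeneous self--similar sets under a Diophantine condition on the angles. For nonlinear planar systems there are theorems on all projections, by Bruce and Jin \cite{bj}, and on overlaps, by Feng and Rapaport \cite{fr}, but we know of no earlier result in the literature giving \eqref{eq:bound} for all lines. Here we prove a dichotomy for all planar systems, and we solve the problem completely for hyperbolic Julia sets.

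The first half of our argument follows the strategy of Hochman \cite{ho} and Shmerkin \cite{sh}, and uses the inverse theorem of \cite{sh}. As in \cite{su}, it is applied to the worst case over all lines and all scales. Instead of assuming a separation condition, we use the inverse theorem to show that an extremal slice is essentially a product set. In the second half we complexify a real curve, as Eremenko \cite{er} did for invariant curves, and apply Levin's theorem \cite{le} on symmetries of Julia sets and the local rigidity theorem of Ji and Xie \cite{jx} (see also \cite{dfg}).

We now fix the setting. Take a finite strongly connected directed graph. To each vertex $p$ attach a bounded domain $\Omega_p\subset\C$, and to each edge $e$ from $p$ to $q$ a univalent map $\fii_e\colon\Omega_q\to\Omega_p$ with relatively compact image. A \emph{word} is a finite path $u=e_1\cdots e_n$, possibly empty, and $\fii_u=\fii_{e_1}\circ\cdots\circ\fii_{e_n}$. There are unique non--empty compact sets $E_p\subset\Omega_p$ with $E_p=\bigcup\fii_e(E_q)$, the union being over the edges leaving $p$. We assume that they are infinite, and put $E=\bigcup_pE_p$ and $t=\dimh(E)$. Fix points $x_p\in E_p$. For a word $u$ ending at $q$, write
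\[
  E_u=\fii_u(E_q),\qquad z_u=\fii_u(x_q),\qquad r_u=\diam(E_u).
\]
For $n\ge0$, let $\Lambda_n$ consist of the words with $r_u\le2^{-n}$ that have no shorter initial segment with this property. We call these data a \emph{system} if the following holds.
\begin{itemize}
\item[(S)] The number of words $u\in\Lambda_n$ for which $E_u$ meets a given disc of radius $2^{-n}$ is bounded independently of $n$ and of the disc.
\end{itemize}
This follows from the open set condition. Thus a finite holomorphic system as in \cite{mu,ka} is, after shrinking its domain, a system with one vertex. Next let $f$ be a hyperbolic rational map with Julia set $J$. After a M\"obius conjugation and passing to an iterate, $J\subset\C$ and $|f'|>4$ on $J$. The elements of a fine Markov partition \cite{pu}, discs around them, and the branches of $f^{-1}$ then form a system with $E=J$.

Logarithms are to base $2$. The constants in $O(\cdot)$ and $\asymp$ depend only on the system and on constants of the same kind in the hypotheses, unless a subscript says otherwise. A \emph{chart} at $p$ is a univalent map $\chi\colon\Omega_p\to\C$ with $\chi(x_p)=0$ and $|\chi'(x_p)|=1$. By Koebe's theorem the charts form a compact family and are uniformly bi--Lipschitz on compact sets. Moreover $r_{uv}\asymp r_ur_v$, and $|(\chi\circ\fii_u)'|\asymp r_u$ on compact sets. It is also standard that $\#\Lambda_n\asymp2^{tn}$; see \cite{mu2,pu}.

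A \emph{past} is a left infinite path $a=\cdots e_2e_1$, and $a|_n=e_n\cdots e_1$. If $a$ ends at $q$, its \emph{linearizing coordinate} is the chart
\[
  \psi_a=\lim_{n\to\infty}\frac{\fii_{a|_n}-z_{a|_n}}{\fii_{a|_n}'(x_q)}.
\]
These are the usual limit geometries; see for instance \cite{bf}. By Koebe's theorem again, if a word $v$ ends with $a|_n$ and $\chi$ is any chart, then $\chi\circ\fii_v$ followed by a suitable complex affine map is within $O(r_{a|_n})$ of $\psi_a$ on compact sets. We define the Hausdorff dimension of a set of pasts by using covers by the cylinders $[u]=\{a:a\text{ ends with }u\}$, giving $[u]$ the diameter $r_u$.

Finally, an \emph{arc} is a germ $L$ of a regular real analytic curve at a point of some $E_q$. We put
\[
  A(L)=\{a: a\text{ ends at }q\text{ and }\psi_a(L)\text{ is contained in a line}\}.
\]

\section{Main results}

Write $\hC$ for the Riemann sphere and $\hR=\R\cup\{\infty\}$. A \emph{real model} of a rational map $f$ is a pair $(\Pi,h)$ of non--constant rational maps such that $h$ has real coefficients and $f^k\circ\Pi=\Pi\circ h$ for some $k\ge1$. The curve $\Pi(\hR)$ is then mapped into itself by $f^k$, and it meets $J$ in the set $\Pi(J(h)\cap\hR)$.

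\begin{theorem}\label{thm:julia}
Let $f$ be a hyperbolic rational map of degree at least two, with Julia set $J$ of dimension $t$. Then either
\[
  \dimh(J\cap M)\le\max\{0,t-1\}
\]
for every $C^1$--curve $M$, or $f$ has a real model $(\Pi,h)$ such that
\[
  \dimh(J\cap M)\le\dimh\bigl(J\cap\Pi(\hR)\bigr)
\]
for every $C^1$--curve $M$.
\end{theorem}

Together with Marstrand's theorem this gives the exact formula
\[
  \sup_M\dimh(J\cap M)=\max\{t-1,\kappa(f)\},
\]
where $\kappa(f)$ is the supremum of $\dimh(J(h)\cap\hR)$ over the real models of $f$, and is zero if there are none. In particular, if $t\le1$ and $f$ has no real model, then every $C^1$--curve meets $J$ in a set of dimension zero. For polynomials the exceptional curves are as simple as possible.

\begin{corollary}\label{cor:poly}
Let $f$ be a hyperbolic polynomial of degree $d\ge2$ which is not conjugate to $z^d$. Then either \eqref{eq:bound} holds for $E=J$ and all $C^1$--curves, or the largest value of $\dimh(J\cap M)$ is attained on a straight line that is mapped into itself by an iterate of $f$.
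\end{corollary}

Both statements rest on the following theorem, which holds for all systems.

\begin{theorem}\label{thm:general}
For every system and every $C^1$--curve $M$,
\[
  \dimh(E\cap M)\le\max\Bigl\{t-1,\ \sup_L\dimh A(L)\Bigr\},
\]
where the supremum is over all arcs. In particular, either \eqref{eq:bound} holds for every $C^1$--curve, or some arc is straight in the linearizing coordinates of a set of pasts of positive dimension.
\end{theorem}

The proofs give the same bounds for the upper box dimension when $M$ is a compact subarc of a $C^1$--curve. We proceed in four steps. We first bound all intersections by one exponent $\alpha$. Assuming $\alpha>\max\{0,t-1\}$, we next find a product structure in the extremal slices, and then pass to a limit to obtain an arc with many pasts. In the last step we classify such arcs for rational maps.

\subsection*{Counting along lines}

Let $\WW_k$ be the set of words with $C_0^{-1}\le2^kr_u\le C_0$. Here $C_0$ is so large that $\Lambda_k\subset\WW_k$, and that $u\in\WW_k$ whenever $v\in\Lambda_n$ and $vu\in\Lambda_{n+k}$. For a chart $\chi$ at $p$, the \emph{row} of a word $u\in\WW_k$ starting at $p$ is the integer $\lfloor2^k\im\chi(z_u)\rfloor$. Let $N_k(\chi,i)$ be the number of words in row $i$, and put
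\[
  N_k=\sup_{\chi,i}N_k(\chi,i),\qquad\alpha=\limsup_{k\to\infty}\frac{\log N_k}{k}.
\]
Non--integer subscripts of $N$ are to be rounded. We shall repeatedly use the following fact.
\begin{itemize}
\item[(C)] Let $\chi$ be a chart and $r_v\asymp2^{-n}$. Then there are $O(N_k)$ words $u$ with $r_u\asymp2^{-k}$ for which $\im\chi(z_{vu})$ lies in a given interval of length $O(2^{-n-k})$.
\end{itemize}
Indeed, up to an additive constant, $2^n\chi\circ\fii_v$ is a chart multiplied by a positive number $\asymp1$. Moreover, each such $u$ becomes a word of $\WW_k$ after adding or deleting boundedly many final letters.

\begin{lemma}\label{lem:curves}
Every $C^1$--curve $M$ satisfies $\dimh(E\cap M)\le\alpha$.
\end{lemma}

\begin{proof}
Fix $k$ and a compact subarc $M_0$ of $M$. If $n$ is large and $v\in\Lambda_n$, then $M_0\cap E_v$ lies within $2^{-n-k}$ of a line. Apply (C) with $\chi$ an isometry making this line horizontal. We see that $v$ has $O(N_k)$ extensions $v'\in\Lambda_{n+k}$ for which $E_{v'}$ meets $M_0$. By iteration, the upper box dimension of $E\cap M_0$ is at most $(\log N_k+O(1))/k$. Now let $k\to\infty$.
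\end{proof}

For $\delta>0$ define the set of \emph{rich rows} and its exponent by
\[
  R_k^\delta(\chi)=\{i:N_k(\chi,i)\ge2^{(\alpha-\delta)k}\},\qquad
  \beta(\delta)=\limsup_{k\to\infty}\frac1k\log\sup_\chi\#R_k^\delta(\chi).
\]
Rich rows exist for infinitely many $k$, so $\beta(\delta)$ decreases to a limit $\beta\ge0$ as $\delta\searrow0$.

We need Shmerkin's inverse theorem \cite[Theorem 2.1]{sh} for the $L^2$--norm. Rescaled to the integers, it contains the following statement.

\begin{quote}
For all $\eta>0$ and $D_0$ there are an integer $D\ge D_0$ and $\eta'>0$ such that the following holds for large $\ell$. Let $R\subset\Z$ be non--empty and let $\nu$ be a probability measure on $\Z$. Suppose that $R$ and the support of $\nu$ have diameter less than $2^{\ell D}/4$, and that $\|\nu*1_R\|_2\ge2^{-\eta'\ell D}(\#R)^{1/2}$. Then there are $R'\subset R$ and positive integers $b_0,\dots,b_{\ell-1}$ with $\#R'=\prod_jb_j$ such that the part of $R'$ in any interval of length $2^{(\ell-j)D}$ is covered by $3b_j$ intervals of length $2^{(\ell-j-1)D}$. Moreover, the set $I=\{j:b_j\ge2^{(1-\eta)D}\}$ satisfies $D\,\#I\ge-\log\|\nu\|_2^2-\eta\ell D$.
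\end{quote}

\begin{lemma}\label{lem:flat}
Suppose $\alpha>t-1$ and let $\eps>0$. There is $\delta_0>0$ such that the following holds for large $k$. Let $\chi$ be a chart and $R\subset R_k^{\delta_0}(\chi)$. Let $\nu$ be a measure on an interval of $O(2^k)$ integers, with total mass at most $1$ and all atoms at most $2^{-\eps k}$. Then
\[
  \|\nu*1_R\|_2\le2^{-\delta_0k}(\#R)^{1/2}.
\]
\end{lemma}

\begin{proof}
Put $c=\alpha+1-t>0$. Take $\eta$ small in terms of $c$ and $\eps$, take $D_0$ large in terms of $\eta$, and let $\delta_0=\min\{\eta,\eta'\}$. Suppose the inequality fails. Then $\nu$ has mass at least $2^{-\delta_0k}$ by Young's inequality, so its normalization has atoms at most $2^{-(\eps-\eta)k}$. We apply the inverse theorem to this normalization, with $k\le\ell D\le k+O_D(1)$, and get
\begin{equation}\label{eq:manyfull}
  D\,\#I\ge(\eps-2\eta)k-O_D(1).
\end{equation}

At least $\#R'\,2^{(\alpha-\eta)k}$ words of $\WW_k$ have their row in $R'$. We count them again, through their initial segments in $\Lambda_{n_j}$, where $n_j=k-(\ell-j)D$. The words with a given initial segment in $\Lambda_{n_j}$ have their rows in an interval of length $O(2^{(\ell-j)D})$. Hence these rows lie in $O(b_j)$ intervals of length $2^{(\ell-j-1)D}$. By (C), the segment has $O(b_jN_D)$ possible extensions in $\Lambda_{n_{j+1}}$. It also has only $O(2^{tD})$ extensions altogether. The first and last few levels contribute a factor $O_D(1)$.

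Since $D$ is large, the number of extensions is at most $b_j2^{(\alpha+2\eta)D}$ for every $j$. For $j\in I$ it is at most $2^{(t+\eta)D}\le b_j2^{(\alpha+2\eta-c)D}$. Therefore
\[
  \#R'\,2^{(\alpha-\eta)k}\le O_D(1)\,\#R'\,2^{(\alpha+2\eta)k-cD\#I}.
\]
This contradicts \eqref{eq:manyfull} for large $k$, provided that $c(\eps-2\eta)>3\eta$.
\end{proof}

We shall use this in a form involving the Shannon entropy $H$. All random variables below take finitely many values.

\begin{lemma}\label{lem:entropy}
Suppose $\alpha>t-1$ and let $\eps>0$. There is $\delta>0$ such that the following holds for large $k$. Let $P,Q,Z$ be random variables, with $P$ and $Q$ integer valued and $Q=O(2^k)$. Suppose each value of $Z$ confines $P$ to an interval of length $O(2^k)$, and determines a chart $\chi_Z$ and a set $R_Z\subset R_k^\delta(\chi_Z)$ with $\#R_Z\le2^{(\beta+\delta)k}$. If
\[
  \PP(Q\notin R_Z)\le\delta,\quad H(Q\,|\,P,Z)\ge(\beta-\delta)k,\quad H(P+Q\,|\,Z)\le(\beta+\delta)k,
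\]
then $H(P\,|\,Z)\le2\eps k$.
\end{lemma}

\begin{proof}
Take $\delta_0$ from Lemma \ref{lem:flat}, and let $\delta\le\delta_0$ be small in terms of $\eps$ and $\delta_0$. Consider the information functions
\[
  I_1=-\log\PP(Q\,|\,P,Z),\quad I_2=-\log\PP(P+Q\,|\,Z),\quad I_3=-\log\PP(P\,|\,Z).
\]
For $s\ge0$ we have $\PP(I_1>(\beta+\delta)k+s,\ Q\in R_Z)\le2^{-s}$, and similarly $\PP(I_1>k+s)=O(2^{-s})$. Hence $\EE(I_1-(\beta+\delta)k)^+\le\delta k+O(1)$. Also $\EE\,2^{I_1-I_2}\le1$, and so $\EE(I_1-I_2)^+=O(1)$. Together with the assumed bounds for $\EE I_1$ and $\EE I_2$, these give $\EE|I_1-\beta k|=O(\delta k)$ and $\EE|I_2-\beta k|=O(\delta k)$. Thus the event
\[
  \mathcal G=\bigl\{Q\in R_Z,\ I_1\ge(\beta-\sqrt\delta)k,\ I_2\le(\beta+\sqrt\delta)k\bigr\}
\]
has probability $1-O(\sqrt\delta)$.

Fix a value of $Z$. Let $\nu$ be the conditional law of $P$, restricted to its atoms of mass at most $2^{-\eps k}$. Let $S$ be the set of values of $P+Q$ whose conditional probability is at least $2^{-(\beta+\sqrt\delta)k}$, so that $\#S\le2^{(\beta+\sqrt\delta)k}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:flat},
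\[
  \PP(\mathcal G,\ I_3\ge\eps k\,|\,Z)\le2^{-(\beta-\sqrt\delta)k}\langle\nu*1_{R_Z},1_S\rangle\le2^{(2\sqrt\delta-\delta_0)k},
\]
which tends to zero. So $\PP(I_3\ge\eps k)=O(\sqrt\delta)$. Since $\EE(I_3-k)^+=O(1)$, we conclude that $H(P\,|\,Z)=\EE I_3\le2\eps k$.
\end{proof}

\subsection*{The product structure of extremal slices}

The next proposition finds nearly the maximal number of small pieces of $E$ that are all crossed by one curve at the same relative positions.

\begin{proposition}\label{prop:product}
Suppose $\alpha>\max\{0,t-1\}$. Along a sequence $T\to\infty$ there are a chart $\psi$, a number $y\in\R$, a vertex $q$, a set $V\subset\Lambda_{T/2}$ of words ending at $q$, and a finite set $X\subset E_q$, all depending on $T$, such that
\begin{enumerate}
\item $\#V\ge2^{\alpha T/2-o(T)}$,
\item $\#X\to\infty$, $\diam(X)\to0$, and the points of $X$ are $2^{-o(T)}$--separated,
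\item $\im\psi(\fii_v(\zeta))=y+O(2^{-T})$ for all $v\in V$ and $\zeta\in X$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the definition of $\beta$, along a sequence $T\to\infty$ there are $\delta_T\to0$ and charts $\psi$ such that $R_T^{\delta_T}(\psi)$ has $2^{\beta T+o(T)}$ elements. Choose a row $Y$ uniformly from this set, and then a word $\omega\in\WW_T$ uniformly from that row. Then
\begin{equation}\label{eq:start}
  H(Y)=\beta T+o(T),\qquad H(\omega\,|\,Y)\ge\alpha T-o(T).
\end{equation}
Write $\omega=vw$ with $v\in\Lambda_{T/2}$. The main point is to prove that
\begin{equation}\label{eq:suffix}
  H(w\,|\,Y)\le\alpha T/2+o(T).
\end{equation}
That is, the second half of $\omega$ has essentially no more freedom than it would have if the first half were known.

Fix $\eps>0$ and take $\delta$ from Lemma \ref{lem:entropy}. Choose $0<\delta'\le\delta$ with $\beta(\delta')<\beta+\delta$. Let $k$ be large in terms of these, and let $T$ be large in terms of $k$. Put $m=\lfloor T/k\rfloor-1$. For $j\le m$ let $\omega_j$ be the initial segment of $\omega$ in $\Lambda_{jk}$, and write $\omega_{j+1}=\omega_ju_j$, so that $u_j\in\WW_k$. Let $j_0$ be the least integer with $j_0k\ge T/2+k$, and write $\omega_j=vw_j$ for $j\ge j_0$.

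Put $g=2^{T/2}\psi\circ\fii_v$, and let $\Delta$ be a point of the lattice $2^{-k}\Z[i]$ nearest to $g'(z_{w_{j_0}})$. Then $|\Delta|\asymp1$. Since $r_{w_{j_0}}=O(2^{-k})$, we have
\begin{equation}\label{eq:lin}
  g(z)-g(z')=(\Delta+O(2^{-k}))(z-z')\qquad(z,z'\in E_{w_{j_0}}).
\end{equation}
Define $\xi_j=\omega_j$ for $j<j_0$, and $\xi_j=(\Delta,w_j)$ for $j\ge j_0$. Then $\xi_j$ is a function of $\omega_j$, and $H(\xi_{j_0})=O(k)$. Furthermore, $\xi_j$ determines a chart $\chi_j$ and a positive number $c_j\asymp1$ such that, on the limit set of the last vertex of $\omega_j$,
\begin{equation}\label{eq:model}
  2^{jk}\bigl(\psi\circ\fii_{\omega_j}-\psi(z_{\omega_j})\bigr)=c_j\chi_j+O(2^{-k}).
\end{equation}
For $j<j_0$ we let $c_j\chi_j$ be the left hand side. For $j\ge j_0$ we let it be $2^{jk-T/2}\Delta\cdot(\fii_{w_j}-z_{w_j})$ and use \eqref{eq:lin}. Now set
\begin{gather*}
  Y_j=\lfloor2^{jk}\im\psi(z_\omega)\rfloor,\qquad Q_j=\lfloor2^k\im\chi_j(z_{u_j})\rfloor,\\
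  P_j=\lfloor c_j^{-1}2^{(j+1)k}\im\psi(z_{\omega_j})\rfloor.
\end{gather*}
By \eqref{eq:model}, $Y_{j+1}=c_j(P_j+Q_j)+O(1)$. We record the following consequences of the definitions.
\begin{itemize}
\item[(a)] $Y$ determines every $Y_j$. Given $\xi_j$, each of $Y_{j+1}$ and $P_j+Q_j$ determines the other up to $O(1)$ choices.
\item[(b)] $\omega_j$ determines $P_j$, and determines $Y_j$ up to $O(1)$ choices. Given $(\xi_j,Y_j)$, the variable $P_j$ lies in an interval of length $O(2^k)$.
\item[(c)] Given $(\xi_j,Q_j)$, the word $u_j$ has at most $N_k(\chi_j,Q_j)$ possible values.
\end{itemize}

Let $\langle\cdot\rangle$ denote the average over $0\le j<m$. The word $\omega$ is determined by $u_0,\dots,u_{m-1}$ and $O(k)$ further bits. Apply the chain rule to $H(\omega\,|\,Y)$, to $H(\omega)=H(Y)+H(\omega\,|\,Y)$, and to $H(Y)$. Using \eqref{eq:start} and (a)--(c), we get, in this order,
\begin{align}
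  \bigl\langle\EE\log N_k(\chi_j,Q_j)\bigr\rangle&\ge\alpha k-O(1),\label{eq:e1}\\
  \bigl\langle H(Q_j\,|\,\omega_j)\bigr\rangle+\log N_k&\ge(\alpha+\beta)k-O(1),\label{eq:e2}\\
  \bigl\langle H(Y_{j+1}\,|\,Y_j)\bigr\rangle&\le\beta k+O(1).\label{eq:e3}
\end{align}

Choose $j$ uniformly at random and independently of $\omega$. Put $P=P_j$, $Q=Q_j$, $Z=(j,\xi_j,Y_j)$ and $R_Z=R_k^{\delta'}(\chi_j)$. Then $\#R_Z\le2^{(\beta+\delta)k}$. Recall that $\log N_k\le\alpha k+o(k)$ as $k\to\infty$. Hence \eqref{eq:e1} and Markov's inequality give $\PP(Q\notin R_Z)\le\delta$. By (b) and \eqref{eq:e2},
\[
  H(Q\,|\,P,Z)\ge\langle H(Q_j\,|\,\omega_j)\rangle-O(1)\ge(\beta-\delta)k.
\]
By (a) and \eqref{eq:e3}, $H(P+Q\,|\,Z)\le(\beta+\delta)k$. Lemma \ref{lem:entropy} now yields
\[
  \bigl\langle H(P_j\,|\,\xi_j,Y_j)\bigr\rangle\le2\eps k.
\]
For $j\ge j_0$, the pair $(\xi_j,u_j)$ determines $\xi_{j+1}$. So by the chain rule, (a) and (c),
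\begin{align*}
  H(w\,|\,Y)&\le O(k)+\sum_{j=j_0}^{m-1}H(u_j\,|\,\xi_j,Y)\\
  &\le O(k)+\sum_{j=j_0}^{m-1}\bigl(H(P_j\,|\,\xi_j,Y_j)+O(1)+\log N_k\bigr)\le(\alpha/2+3\eps)T.
\end{align*}
As $v$ and $w$ do not depend on $k$ or $\eps$, this proves \eqref{eq:suffix}.

Fix a value $i$ of $Y$ for which $H_0=H(w\,|\,Y=i)\le\alpha T/2+o(T)$, and put $y=2^{-T}i$. Say that $v$ and $w$ are \emph{adjacent} if $vw$ belongs to row $i$. There are at least $2^{\alpha T-o(T)}$ adjacent pairs. By (C), the set $V_0$ of first halves that occur has at most $2^{\alpha T/2+o(T)}$ elements. Call $w$ \emph{popular} if $\PP(w\,|\,Y=i)\ge2^{-H_0-1}$. A popular $w$ is adjacent to at least $2^{\alpha T/2-o(T)}$ elements of $V_0$. By Markov's inequality, $w$ is popular with conditional probability at least $1/(H_0+1)$. Hence some $v_0\in V_0$ is adjacent to at least $2^{\alpha T/2-o(T)}$ popular words. At the cost of a factor $O(T^2)$, we keep only those for which $z_w$ lies in one disc of radius $1/T$.

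Fix $0<\eta<1/4$ and an integer $N$. By (S) and (C), a disc of radius $2^{-\eta T}$ contains $z_w$ for at most $O(N_{T/2-\eta T})$ of the retained words. We can therefore select a set $W$ of $2^{\alpha\eta T-o(T)}$ of them whose points $z_w$ are $2^{-\eta T}$--separated. On average, an element of $V_0$ is adjacent to a fraction $2^{-o(T)}$ of $W$. Since $\alpha>0$, the convexity of binomial coefficients shows that some $N$ elements of $W$ have at least $2^{-o(T)}\#V_0\ge2^{\alpha T/2-o(T)}$ common neighbours. Let $V$ be the set of these neighbours, and let $X$ consist of the corresponding $N$ points $z_w$. The proposition follows by letting $\eta\to0$ and $N\to\infty$ slowly enough with $T$.
\end{proof}

\subsection*{Passing to the limit}

Theorem \ref{thm:general} follows at once from Lemma \ref{lem:curves} and the next proposition.

\begin{proposition}\label{prop:arc}
If $\alpha>\max\{0,t-1\}$ and $0<s<\alpha$, then there is an arc $L$ with $\dimh A(L)\ge s$.
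\end{proposition}

\begin{proof}
Take the objects of Proposition \ref{prop:product}. Among the words $u^*$ ending at $q$, the empty word included, choose one maximizing
\[
  r_{u^*}^{-s}\,\#\{v\in V:v\text{ ends with }u^*\}.
\]
Put $V'=\{v':v'u^*\in V\}$ and $r_{u^*}=2^{-n}$. Comparison with the empty word gives $\#V'\ge2^{-sn-O(1)}\#V$, while (C) gives $\#V'=O(N_{T/2-n})$. Since $s<\alpha$, it follows that $n=o(T)$. In particular, the words of $V'$ become arbitrarily long, and the points of $X'=\fii_{u^*}(X)$ are still $2^{-o(T)}$--separated. By maximality, the proportion of $V'$ ending with any given word $u$ is $O(r_u^s)$.

Pass to a subsequence along which $u^*$ starts at a fixed vertex $p$, the sets $X'$ shrink to a point $x\in E_p$, and the uniform measures on $V'$ converge on cylinders to a probability measure $\nu$ on the pasts ending at $p$. Then $\nu[u]=O(r_u^s)$, so the support of $\nu$ has dimension at least $s$.

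Fix points $\zeta_T\in X'$. For $a$ in the support of $\nu$, choose words $v_T\in V'$ converging to $a$, and put
\[
  g_{a,T}=\frac{\psi\circ\fii_{v_T}-\psi(\fii_{v_T}(\zeta_T))}{|(\psi\circ\fii_{v_T})'(\zeta_T)|}.
\]
By (3) of Proposition \ref{prop:product},
\begin{equation}\label{eq:small}
  \im g_{a,T}=O(2^{-T/2})\quad\text{on }X'.
\end{equation}
Every subsequential limit $g_a$ of these maps is $\psi_a$ followed by a complex affine map, and $g_a(x)=0$. Fix one $b$ in the support, pass to a subsequence along which $g_{b,T}\to g_b$, and let $L$ be the germ of $g_b^{-1}(\R)$ at $x$.

Now take any $a$ in the support, and a further subsequence along which $g_{a,T}\to g_a$. On a fixed real interval about $0$, the functions $\phi_T=\im(g_{a,T}\circ g_{b,T}^{-1})$ converge with all derivatives to the real analytic function $\phi=\im(g_a\circ g_b^{-1})$. Consider the points $\re g_{b,T}(\zeta)$, $\zeta\in X'$. Their number tends to infinity and they tend to $0$. By \eqref{eq:small}, applied to both $a$ and $b$, they are $2^{-o(T)}$--separated and $\phi_T=O(2^{-T/2})$ at each of them. So the divided differences of $\phi_T$ of any fixed order at these points tend to zero. Hence all derivatives of $\phi$ vanish at $0$, and $\phi=0$. This says that $g_a(L)\subset\R$, that is, $a\in A(L)$.
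\end{proof}

\subsection*{Arcs with many pasts for a rational map}

From now on $f$ is a hyperbolic rational map of degree $d\ge2$, normalized as in the introduction, and the system is the one with $E=J$. If $J$ lies in a circle, then $f$ preserves this circle and is conjugate to a real map, so Theorem \ref{thm:julia} is trivial. We therefore assume that $J$ lies in no circle. For a meromorphic function $g$ we write $\bar g(z)=\overline{g(\bar z)}$.

Call a univalent map $g\colon B(x,r)\to\C$, where $x\in J$, a \emph{symmetry} if $g^{-1}(J)=J\cap B(x,r)$. Under our assumptions, Levin's theorem \cite[Theorem 1]{le} says that a normal family of symmetries on a fixed disc, with no constant limit functions, is finite. By Koebe's theorem and the compactness of $J$, this has the following uniform version.
\begin{itemize}
\item[(L)] Given $r>0$ and $C\ge1$, the number of symmetries $g$ on $B(x,r)$ with $C^{-1}\le|g'(x)|\le C$ is bounded independently of $x\in J$.
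\end{itemize}
We also use the Ahlfors five islands theorem \cite{be}: if $g$ is a non--constant entire function, then among any five Jordan domains with disjoint closures there is one on which $g^{-1}$ has a univalent branch.

Let $L$ be an arc at $x$ and let $a\in A(L)$. Put $x_n=\fii_{a|_n}(x)$, $L_n=\fii_{a|_n}(L)$ and $\lambda_n=|(f^n)'(x_n)|$. Let $a^n$ be the past obtained by deleting the last $n$ letters of $a$. Since $\psi_{a^n}\circ\fii_{a|_n}$ is an affine image of $\psi_a$, we have $a^n\in A(L_n)$. Precomposing $\psi_{a^n}^{-1}$ with an affine map, we get a map $\Phi_n$ with $\Phi_n(0)=x_n$ and $|\Phi_n'(0)|=1$ which sends the germ of $\R$ to $L_n$. It is univalent on a disc $B(0,\rho)$, where $\rho$ depends only on the system. With suitable choices of orientation,
\begin{equation}\label{eq:poincare}
  \Phi_0(\lambda_nz)=f^n(\Phi_n(z)).
\end{equation}
As $\lambda_n\to\infty$, this extends $\Phi_0$ to a meromorphic function on $\C$, and the same applies to every $\Phi_n$. These are the leaf parametrizations of Lyubich and Minsky \cite{lm}. We write $\Phi_n^a$ when the past has to be indicated.

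\begin{lemma}\label{lem:periodic}
There is an integer $K$, depending only on $f$, with the following property. If $\theta\colon B(w,K)\to\C$ is univalent and $\Phi_0(\theta(w))\in J$, then $\Phi_0\circ\theta$ is not the restriction of a $2\pi i$--periodic function.
\end{lemma}

\begin{proof}
Suppose that it is. For large $n$ the map $\theta_1=\Phi_n(\theta/\lambda_n)$ is univalent on $B(w,K/2)$ and has arbitrarily small image there. By hyperbolicity and Koebe's theorem, some $\theta_2=f^m\circ\theta_1$ is univalent on $B(w,K/4)$ with $K|\theta_2'(w)|\asymp1$. By \eqref{eq:poincare} and the complete invariance of $J$, the sets $\theta_2^{-1}(J)$ and $(\Phi_0\circ\theta)^{-1}(J)$ agree in this disc. So the maps
\[
  z\mapsto\theta_2\bigl(\theta_2^{-1}(z)+2\pi ij\bigr),\qquad j\in\Z,\quad0\le j\le K/100,
\]
are distinct symmetries on a disc of radius $\asymp1$ about $\theta_2(w)$, with derivatives $\asymp1$. For large $K$ this contradicts (L).
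\end{proof}

Next we complexify. The set of all irreducible germs of complex curves in $\hC^2$ is a disjoint union of Riemann surfaces, with the Puiseux parametrizations as coordinates. Let $\gamma=(\gamma_1,\gamma_2)$ be the map sending a germ to its base point. Every non--constant holomorphic map from a Riemann surface to $\hC^2$ lifts canonically through $\gamma$. The map $F=(f,\bar f)$ is finite, so it acts on germs and maps each component onto a component by a finite branched covering.

Let $S$ be the component containing the complex germ through $\{(z,\bar z):z\in L\}$. It depends only on $L$. The involution $(z,w)\mapsto(\bar w,\bar z)$ fixes this germ, so it induces an antiholomorphic involution $\iota$ of $S$, and $\gamma_2$ is the complex conjugate of $\gamma_1\circ\iota$. Given $a\in A(L)$, let $S_n$ be the component corresponding to $L_n$, let $F_n\colon S_n\to S$ be induced by $F^n$, and let $g_n\colon\C\to S_n$ be the lift of $(\Phi_n,\bar\Phi_n)$. Since $\lambda_n$ is real,
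\begin{equation}\label{eq:tower}
  g_0(\lambda_nz)=F_n(g_n(z)),\qquad\Phi_n=\gamma_1\circ g_n.
\end{equation}

\begin{proposition}\label{prop:compact}
If $A(L)$ is uncountable, then $S$ is compact.
\end{proposition}

\begin{proof}
Suppose not. Then no $S_n$ is compact. Since $g_n$ is non--constant, each $S_n$ is isomorphic to $\C$ or to $\C\setminus\{0\}$.

Assume first that $S_n=\C\setminus\{0\}$ for some $a$ and $n$. Write $g_n=\exp\circ\,g$ with $g$ entire, and put $w=g(0)$. Apply the five islands theorem to $g$ and the discs $B(w+2\pi iKj,K)$, $0\le j\le4$. We get a univalent $\theta$ on $B(w,K)$ with $g_n\circ\theta=\exp$. Then $\Phi_n\circ\theta=\gamma_1\circ\exp$ is periodic and takes the value $x_n\in J$ at $w$. This contradicts Lemma \ref{lem:periodic} for $L_n$ and $a^n$.

So $S$ and all the $S_n$ may be identified with $\C$, and the maps $F_n$ are polynomials. The function $\gamma_1$ on $S$ is transcendental. Otherwise $\gamma_2$ would be rational too, and the lift of $\gamma$ would be a non--constant holomorphic map from the sphere to $S=\C$. By Picard's theorem, $\gamma_1^{-1}(J)$ is unbounded in $S$.

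Assume next that $m=\deg F_n\ge5K$ for some $a$ and $n$. Near infinity we have $F_n(z)=b(z)^m$ with $b$ univalent. Choose $w$ with $\gamma_1(e^w)\in J$ and $\re w$ very large. The five maps
\[
  \eta_j(z)=b^{-1}\Bigl(\exp\frac{z+2\pi iKj}{m}\Bigr),\qquad0\le j\le4,
\]
are univalent near the closure of $B(w,K)$, map this closed disc onto disjoint sets, and satisfy $F_n\circ\eta_j=\exp$. By the five islands theorem, $\eta_j=g_n\circ\theta$ for some $j$ and some univalent $\theta$ on $B(w,K)$. Then \eqref{eq:tower} gives $\Phi_0(\lambda_n\theta)=\gamma_1\circ\exp$, which again contradicts Lemma \ref{lem:periodic}.

Hence for every $a\in A(L)$ the non--decreasing sequence $\deg F_n$ is eventually constant. There are only countably many words. So after replacing $L$ by a suitable $L_n$, there is an uncountable set $A'\subset A(L)$ of pasts for which every $F_n$ has degree one. For $a\in A'$, \eqref{eq:tower} shows that $g_0$ is injective on $B(0,\lambda_n\rho)$ for all $n$, and hence affine. Consequently, after fixing an orientation of $L$, the functions $\Phi_0^a$ with $a\in A'$ are all equal to one function $\Phi$.

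Let $r$ be large. For $a\in A'$, let $n=n(a)$ be the least integer with $\lambda_n\ge r$, and put $\Theta_a(z)=\Phi_n^a(rz/\lambda_n)$ on $B(0,\rho)$. These maps are univalent, $|\Theta_a'(0)|\asymp1$, and $f^n(\Theta_a(z))=\Phi(rz)$. Thus $\Theta_a^{-1}(J)$ does not depend on $a$. For a fixed $a'\in A'$, the maps $\Theta_a\circ\Theta_{a'}^{-1}$ are therefore symmetries on a disc of radius $\asymp1$, with derivatives $\asymp1$. By (L), the points $\Theta_a(0)=\fii_{a|_{n(a)}}(x)$ take $O(1)$ values. The words $a|_{n(a)}$ have size $\asymp1/r$, so by (S) there are $O(1)$ of them. Letting $r\to\infty$ we find that $A'$ is finite, a contradiction.
\end{proof}

For an irreducible algebraic curve $\Gamma\subset\hC^2$, put $\Gamma_\R=\{z:(z,\bar z)\in\Gamma\}$.

\begin{proposition}\label{prop:finite}
There is a finite family $\mathcal Z$ of irreducible algebraic curves in $\hC^2$, each with $\Gamma_\R$ infinite, such that $F$ maps $\mathcal Z$ into itself and
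\[
  \dimh A(L)\le\max_{\Gamma\in\mathcal Z}\dimh(J\cap\Gamma_\R)
\]
for every arc $L$ for which $A(L)$ is uncountable.
\end{proposition}

\begin{proof}
Let $\mu$ be the measure of maximal entropy of $f$, and $\bar\mu$ that of $\bar f$. The support of $\mu$ is $J$, $f^*\mu=d\mu$, and $\mu$ has continuous local potentials \cite{si}. Let $A(L)$ be uncountable. Then $S$ is compact, and $\gamma_1$ and $\gamma_2$ have the same degree on $S$ because of $\iota$. Hence $\gamma_1^*\mu-\gamma_2^*\bar\mu=dd^cU$ for a continuous function $U$ on $S$, which depends only on $L$. Pulling back by $z\mapsto g_0(\lambda_nz)$ and using \eqref{eq:poincare}, we get for all $a\in A(L)$ that
\begin{equation}\label{eq:potential}
  \Phi_n^*\mu-\bar\Phi_n^*\bar\mu=d^{-n}\,dd^c\bigl(U(g_0(\lambda_nz))\bigr).
\end{equation}

By a \emph{limit map} of $L$ we mean a locally uniform limit $\Phi$ on $B(0,\rho)$ of maps $\Phi_{n_i}^{a_i}$, where $a_i\in A(L)$ and $n_i\to\infty$. It is univalent. Since $U$ is bounded, \eqref{eq:potential} shows that $\Phi^*\mu$ is invariant under complex conjugation. Thus the reflection $\sigma(z)=\Phi\bigl(\overline{\Phi^{-1}(z)}\bigr)$ of $\Phi(B(0,\rho))$ preserves $\mu$, and hence $J$.

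The map $z\mapsto\overline{\sigma(z)}$ is biholomorphic, and locally it carries $J$ to $J(\bar f)$ and $\mu$ to $\bar\mu$. Ji and Xie \cite[Theorem 1.7]{jx} prove that if a local biholomorphism matches the Julia sets and the measures of maximal entropy of two non--exceptional rational maps, then its graph lies in an irreducible algebraic curve. Our maps are non--exceptional, as $J$ is neither the sphere nor contained in a circle. So the image of $(\Phi,\bar\Phi)$ lies in such a curve $\Gamma(\Phi)$. Let $\mathcal Z$ be the family of all these curves, over all limit maps of all $L$ with $A(L)$ uncountable.

Suppose the base points $\Phi(0)$ of two limit maps are closer than a small constant. Then the composition of their reflections is a symmetry on a disc of radius $\asymp1$, with derivative $\asymp1$. So $\mathcal Z$ is finite by (L). If $\Phi_{n_i}^{a_i}\to\Phi$, then a subsequence of $\Phi_{n_i-1}^{a_i}$ converges to a limit map $\tilde\Phi$, and $f(\Phi(z))=\tilde\Phi(\lambda z)$ near $0$ for some $\lambda>0$. Hence $F(\Gamma(\Phi))=\Gamma(\tilde\Phi)$.

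It remains to bound the dimension. Put $C=\bigcup_{\Gamma\in\mathcal Z}\Gamma_\R$ and let $s>\dimh(J\cap C)$. Let $\Sigma$ be the compact set of right infinite paths that are limits of words $a_i|_{n_i}$, read from the left, with $a_i\in A(L)$ and $n_i\to\infty$. The point of $J$ coded by such a path is the base point of a limit map, so it lies in $C$. Choose $C_1\ge1$ with $r_{uv}\le C_1r_ur_v$ for all words. Since $\mathcal H^s(J\cap C)=0$, (S) provides a finite set $W$ of non--empty words such that every path of $\Sigma$ begins with a word of $W$ and
\[
  \sum_{u\in W}(C_1r_u)^s\le\tfrac12.
\]
By compactness there is $n_0$ such that $a|_n$ begins with a word of $W$ whenever $a\in A(L)$ and $n\ge n_0$. Therefore every $a|_n$ is a concatenation of words of $W$ followed by a word of length less than $n_0$. The sum of $r_u^s$ over all such concatenations $u$ with at least $j$ factors is $O_{n_0}(2^{-j})$. As $n\to\infty$ the number of factors tends to infinity, and so $\dimh A(L)\le s$.
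\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:julia}]
If $\alpha\le\max\{0,t-1\}$, the first alternative holds by Lemma \ref{lem:curves}. Otherwise Propositions \ref{prop:arc} and \ref{prop:finite} give $\Gamma\in\mathcal Z$ with $\dimh(J\cap\Gamma_\R)\ge\alpha$. The map $f$ is locally bi--Lipschitz near $J$, so $F(\Gamma)$ has the same property. As $\mathcal Z$ is finite, we may assume that $F^k(\Gamma)=\Gamma$ for some $k\ge1$.

Let $\gamma\colon S\to\Gamma$ now denote the normalization of $\Gamma$. Then $F^k$ lifts to a map $h\colon S\to S$ with $\gamma_1\circ h=f^k\circ\gamma_1$, and $\deg h=d^k\ge2$. So $S$ is a sphere or a torus. On a torus the repelling cycles of $h$ would be dense, and then $J=\hC$, which is impossible. Hence $S$ is a sphere. The involution $\iota$ commutes with $h$, and it has fixed points because $\Gamma_\R$ is infinite. In a suitable coordinate it is therefore complex conjugation, and $h$ is real. With $\Pi=\gamma_1$, the set $\Gamma_\R$ differs from $\Pi(\hR)$ by finitely many points. Thus $(\Pi,h)$ is a real model, and by Lemma \ref{lem:curves}
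\[
  \dimh(J\cap M)\le\alpha\le\dimh\bigl(J\cap\Pi(\hR)\bigr)
\]
for every $C^1$--curve $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
We return to the coordinate in which $f$ is a polynomial. If $J$ lies in a circle, the reflection in this circle commutes with $f$. It must fix $\infty$, since $f$ is not conjugate to $z^d$. So the circle is an invariant line containing $J$.

Otherwise we may assume that we are in the second case of the previous proof. The finite sets $\gamma_1^{-1}(\infty)$ and $\gamma_2^{-1}(\infty)$ in $S$ are completely invariant under $h$. If their union had two points, $h$ would be conjugate to a power map, and $J$ would be locally a smooth curve. By \cite{evs}, $J$ would then lie in a circle. So both sets consist of the same point $w$, and $\iota(w)=w$.

Let $B$ be a B\"ottcher coordinate of $f^k$ at infinity. The function $\phi=(B\circ\gamma_1)/(\bar B\circ\gamma_2)$ is holomorphic and non--zero at $w$, and $\phi\circ h$ is the $d^k$--th power of $\phi$. Since $h$ is critical at $w$, comparing the orders of vanishing of $\log(\phi/\phi(w))$ on the two sides shows that $\phi$ is constant. So $\gamma_2$ is a function of $\gamma_1$ near $w$. As $\gamma$ is generically injective and $w$ is the only pole of $\gamma_1$, it follows that $\Pi=\gamma_1$ has degree one. Thus $\Pi(\hR)$ is a circle through $\Pi(w)=\infty$, that is, a line.
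\end{proof}

\begin{remark}
Real models of rational maps are studied in \cite{er} and \cite{sun}. In the latter, the invariant curves they produce for non--exceptional polynomials are shown to lie in circles, in agreement with Corollary \ref{cor:poly}. Theorem \ref{thm:general} says nothing about systems of similitudes, where every line is straight in all linearizing coordinates. It thus complements the results of \cite{sh,su,wu}. For a general nonlinear system, we do not know whether the failure of \eqref{eq:bound} forces a subsystem to lie on an analytic curve, as it does for rational maps.
\end{remark}

\begin{thebibliography}{99}

\bibitem{bf} T. Bedford and A. M. Fisher, \emph{Ratio geometry, rigidity and the scenery process for hyperbolic Cantor sets}, Ergodic Theory Dynam. Systems \textbf{17} (1997), 531--564.

\bibitem{be} W. Bergweiler, \emph{A new proof of the Ahlfors five islands theorem}, J. Anal. Math. \textbf{76} (1998), 337--347.

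\bibitem{bj} C. Bruce and X. Jin, \emph{Projections of Gibbs measures on self-conformal sets}, Nonlinearity \textbf{32} (2019), 603--621.

\bibitem{dfg} R. Dujardin, C. Favre and T. Gauthier, \emph{When do two rational functions have locally biholomorphic Julia sets?}, Trans. Amer. Math. Soc. \textbf{376} (2023), 1601--1624.

\bibitem{er} A. Eremenko, \emph{Invariant curves and semiconjugacies of rational functions}, Fund. Math. \textbf{219} (2012), 263--270.

\bibitem{evs} A. Eremenko and S. van Strien, \emph{Rational maps with real multipliers}, Trans. Amer. Math. Soc. \textbf{363} (2011), 6453--6463.

\bibitem{fr} Z. Feng and A. Rapaport, \emph{Dimension of self-conformal measures associated to an exponentially separated holomorphic IFS}, arXiv:2608.17137.

\bibitem{fu} H. Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, Problems in Analysis, Princeton Univ. Press, 1970, 41--59.

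\bibitem{ho} M. Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. \textbf{180} (2014), 773--822.

\bibitem{jx} Z. Ji and J. Xie, \emph{Local rigidity of Julia sets}, arXiv:2302.02562.

\bibitem{ka} A. K\"aenm\"aki, \emph{On the geometric structure of the limit set of conformal iterated function systems}, Publ. Mat. \textbf{47} (2003), 133--141.

\bibitem{le} G. M. Levin, \emph{Symmetries on Julia sets}, Math. Notes \textbf{48} (1990), 1126--1131.

\bibitem{lm} M. Lyubich and Y. Minsky, \emph{Laminations in holomorphic dynamics}, J. Differential Geom. \textbf{47} (1997), 17--94.

\bibitem{mar} J. M. Marstrand, \emph{Some fundamental geometrical properties of plane sets of fractional dimensions}, Proc. London Math. Soc. \textbf{4} (1954), 257--302.

\bibitem{ma} P. Mattila, \emph{On the structure of self-similar fractals}, Ann. Acad. Sci. Fenn. Ser. A I Math. \textbf{7} (1982), 189--195.

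\bibitem{mu} R. D. Mauldin and M. Urba\'nski, \emph{Dimensions and measures in infinite iterated function systems}, Proc. London Math. Soc. \textbf{73} (1996), 105--154.

\bibitem{mu2} R. D. Mauldin and M. Urba\'nski, \emph{Graph Directed Markov Systems}, Cambridge Univ. Press, 2003.

\bibitem{pu} F. Przytycki and M. Urba\'nski, \emph{Conformal Fractals: Ergodic Theory Methods}, Cambridge Univ. Press, 2010.

\bibitem{sh} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. \textbf{189} (2019), 319--391.

\bibitem{su} P. Shmerkin and S. Usuki, \emph{Markov-driven self-similar measures and non-homogeneous slicing}, arXiv:2611.00962.

\bibitem{si} N. Sibony, \emph{Dynamique des applications rationnelles de $\mathbf P^k$}, Panor. Synth\`eses \textbf{8}, Soc. Math. France, 1999, 97--185.

\bibitem{sun} H. Sun, \emph{Invariant real curves arising from semiconjugacies of rational maps}, arXiv:2611.26184.

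\bibitem{wu} M. Wu, \emph{A proof of Furstenberg's conjecture on the intersections of $\times p$- and $\times q$-invariant sets}, Ann. of Math. \textbf{189} (2019), 707--751.

\end{thebibliography}

\end{document}
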